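\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\dd}{\mathsf d}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\veps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\title{Doubling and topology of non-collapsed RCD spaces with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
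We prove Mondino's conjecture that every non-collapsed $\RCD(K,3)$ space is homeomorphic to an orbifold, possibly with boundary. The homeomorphism type is stable under non-collapsed Gromov--Hausdorff convergence of compact spaces. The main step is a proof of the doubling conjecture in every dimension: the double of a non-collapsed $\RCD(K,n)$ space along its boundary is $\RCD(K,n)$. We also show that the ramified orientable double cover is $\RCD(K,n)$ in every dimension. Consequently, boundary points and non-orientability persist in non-collapsed limits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns non-collapsed $\RCD(K,n)$ spaces $(X,\dd,\HH^n)$, $n\ge2$, whose boundary $\partial X$, in the sense of \cite{DPG18}, may be nonempty. The first result determines their local topology in dimension three.

\begin{Thm}\label{T:orbifold} (Orbifold structure theorem).
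Let $X$ be a non-collapsed $\RCD(K,3)$ space. Let $\mathcal P$ be the set of points having a tangent cone with cross-section homeomorphic to $\RP^2$. Then:
\begin{enumerate}
\item $\mathcal P$ is locally finite and disjoint from $\partial X$;
\item $X\setminus\mathcal P$ is a topological $3$-manifold with boundary, and its manifold boundary is $\partial X$;
\item every point of $\mathcal P$ has a neighborhood homeomorphic to $C(\RP^2)$.
\end{enumerate}
\end{Thm}

This settles the conjecture of Mondino recorded in \cite{BPS24}. Bru\`e, Pigati and Semola \cite{BPS24} treated the case $\partial X=\mathcal P=\emptyset$, and Deng and Pigati \cite{DP25} the case $\partial X=\emptyset$. We use their results. In the presence of boundary, a manifold structure was known outside a closed set of codimension two, by Bru\`e, Naber and Semola \cite{BNS22}. The classification and stability theorems of \cite{DP25} extend as follows.

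\begin{Cor}\label{C:positive} (Topological classification).
A non-collapsed $\RCD(K,3)$ space with $K>0$ and nonempty boundary is homeomorphic to the closed $3$-ball or to the compact cone over $\RP^2$.
\end{Cor}

\begin{Thm}\label{T:stability} (Topological stability theorem).
For all $v,D>0$ there is $\veps>0$ with the following property. Two non-collapsed $\RCD(-2,3)$ spaces, with or without boundary, of volume at least $v$ and diameter at most $D$ are homeomorphic if their Gromov--Hausdorff distance is less than $\veps$.
\end{Thm}

These statements rest on our second main result, which holds in all dimensions. Write $DX$ for two copies of $X$ glued along $\partial X$, with the induced length distance.

\begin{Thm}\label{T:double} (Doubling theorem).
If $X$ is a non-collapsed $\RCD(K,n)$ space with $\partial X\ne\emptyset$, then $DX$ is a non-collapsed $\RCD(K,n)$ space without boundary.
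\end{Thm}

The corresponding theorem for Alexandrov curvature bounds is due to Perelman \cite{P91}. For Ricci bounds, the result was known for smooth convex domains \cite{PS20}, for spaces that are also Alexandrov \cite{KKS23}, and for non-collapsed limits of manifolds with convex boundary (Ketterer; see the account in \cite{PPV26}). The general statement is the doubling case of \cite[Conjecture 1.6]{KKS23}. We do not treat the gluing of two different spaces.

Pasqualetto, Peng and Violo \cite{PPV26} recently studied necessary conditions for the doubling conjecture. By their implications, Theorem~\ref{T:double} gives the Laplacian comparison for the distance from the boundary asked for in \cite[Open Question 7.3]{BNS22}, as well as a lower density bound for $\partial X$. It also answers the question on stability of boundary points left open in \cite{BNS22}.

\begin{Cor}\label{C:boundary} (Stability of the boundary).
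Let $(X_i,p_i)\to(X,p)$ be a non-collapsed convergent sequence of non-collapsed $\RCD(K,n)$ spaces. Then $\partial X_i\to\partial X$ in the Kuratowski sense. If $\partial X\ne\emptyset$, then $DX_i\to DX$.
\end{Cor}

The same proof applies to the ramified double cover of Brena, Bru\`e and Pigati \cite{BBP24} and answers their question about its curvature. The answer was known for Ricci limits \cite{BBP24} and for $n=3$ \cite{DP25}.

\begin{Thm}\label{T:cover} (Regularity of the ramified double cover).
If $X$ is a non-orientable non-collapsed $\RCD(K,n)$ space without boundary, then its ramified double cover is an orientable non-collapsed $\RCD(K,n)$ space without boundary.
\end{Thm}

This removes the hypothesis on the covers from \cite[Theorem 4.2]{BBP24}. Thus, in any dimension, if $(X_i,p_i)\to(X,p)$ is a non-collapsed sequence without boundary and $B_R(p_i)$ is non-orientable for a fixed $R$, then $X$ is non-orientable and the ramified double covers converge to that of $X$.

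\subsection{Outline of the proof}
Functions on either double split into even and odd parts. For $DX$ this is the splitting into Neumann and Dirichlet functions, as in \cite{PS20}. Even functions live on $X$, so the task is to prove Bochner's inequality for odd functions.

Section~\ref{S:main} does this where the boundary is almost flat. In the smooth case, the boundary term in Bochner's formula is the second fundamental form for a Neumann function and the mean curvature for a Dirichlet function, and one is the trace of the other. We take this trace on thin layers $\{s<u<2s\}$ of a Dirichlet function $u$, using the gradients of $n-1$ Neumann harmonic functions as a frame. The frame may degenerate at the boundary, so it is renormalized at each scale, as in the transformation theorems of \cite{CJN21,BNS22}. The resulting errors need not be small at any given scale. They are absorbed by the Hessian terms after averaging over $s$.

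Section~\ref{S:double} removes the closed set where Bochner's inequality might still fail. As in \cite{BPS24,DP25}, a Baire category argument gives a point at which all blow-ups along this set are cones. We prove that the cover is nontrivial over each such cone, which forces odd functions to decay and makes the set removable. The approach to the $\RCD$ condition through gradient bounds and cutoffs follows the removability results of \cite{Ho18,AS26}.

In dimension three, $DX$ is then a manifold near $\partial X$ by \cite{DP25}. This does not yet prove Theorem~\ref{T:orbifold}, because the fixed surface of an involution can be wild \cite{Bi52}. Section~\ref{S:orbifold} excludes this, and Section~\ref{S:stability} proves Theorem~\ref{T:stability}.

\section{Preliminaries}

All $\RCD$ spaces are non-collapsed, and integrals are taken with respect to $\HH^n$ unless indicated. We write $B_r(E)$ for the $r$-neighborhood of $E$, and $\rho=\dd(\cdot,\partial X)$. The density $\theta(x)=\lim_{r\to0}\HH^n(B_r(x))/(\omega_nr^n)\le1$ is lower semicontinuous. We use freely the convergence of volumes, the dimension bounds for the singular strata $\mathcal S^k$, and the fact that volume cones are metric cones \cite{DPG16,DPG18}.

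\subsection{Calculus}
Suppose $\Delta u=g$ in an open subset of $X$, with $g$ locally Lipschitz. Then $u$ is locally Lipschitz, $\nabla^2u\in L^2_\loc$, $|\nabla u|^2\in W^{1,2}_\loc$, and
\begin{equation}\label{E:bochner}
\tfrac12\Delta|\nabla u|^2\ge|\nabla^2u|^2+\nabla u\cdot\nabla g+K|\nabla u|^2,\qquad \tr\nabla^2u=g.
\end{equation}
The tangent module has dimension $n$; see \cite{G18,Ha18,DPG18}. The open set may meet $\partial X$, in which case the equation includes the Neumann condition. If $Kr^2\ge-1$, then \cite{J14}
\begin{equation}\label{E:gradient}
\sup_{B_{r/2}(x)}|\nabla u|\le C(n)\Big(r^{-1}\sup_{B_r(x)}|u|+r\sup_{B_r(x)}|\Delta u|\Big).
\end{equation}
Under convergence of spaces, uniformly bounded functions with uniformly bounded Laplacians subconverge locally uniformly and strongly in $W^{1,2}_\loc$, and harmonic functions on the limit are locally limits of harmonic functions \cite{AH18}.

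A \emph{test function} is a compactly supported Lipschitz function with bounded Laplacian. Cutoff test functions exist by \cite{MN19}. We use the mean value inequality in the following weak form. Let $K\ge-1$, $b\ge0$ and $0\le f\in L^1(B_1(x))$, and suppose $\int f\Delta\varphi\ge-\Lambda\int(f+b)\varphi$ for all nonnegative test functions supported in $B_1(x)$. Then
\begin{equation}\label{E:mean}
\sup_{B_{1/2}(x)}f\le C(n,\Lambda)\Big(\fint_{B_1(x)}f+b\Big).
\end{equation}
Indeed, one differentiates $e^{\Lambda t}\int(f+b)\zeta\,p_t(z,\cdot)$, with $\zeta$ a cutoff, and applies the Gaussian bounds of \cite{JLZ16} for $p_t$ and $\nabla p_t$ on the support of $\nabla\zeta$.

\subsection{The boundary}
By definition, $\partial X$ is the closure of $\mathcal S^{n-1}\setminus\mathcal S^{n-2}$. We have $\theta\le1/2$ on $\partial X$.

\begin{Def}
A ball $B_r(p)$ with $p\in\partial X$ is \emph{$\delta$-flat} if $Kr^2\ge-\delta$ and the following hold for all $x\in\partial X\cap B_r(p)$ and $s\le r$:
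\begin{enumerate}
\item there is a $\delta s$-Gromov--Hausdorff approximation $y=(y',y_n)$ from $B_s(x)$ to $B_s(0)\subset\R^n_+$ with $y(x)=0$ and $|y_n-\rho|\le\delta s$, which we call a \emph{chart};
\item $\frac12\le\HH^{n-1}(\partial X\cap B_s(x))/(\omega_{n-1}s^{n-1})\le2$.
\end{enumerate}
\end{Def}

We need the following parts of \cite[Theorems 1.2, 1.4, 1.6 and 8.1]{BNS22}.

\begin{Thm}\label{T:BNS}
Let $X_i\to X$ be a non-collapsed sequence of $\RCD(K,n)$ spaces, possibly constant.
\begin{enumerate}
\item Each $x\in\mathcal S^{n-1}\setminus\mathcal S^{n-2}$ has the unique tangent cone $\R^n_+$, and near $x$ the pair $(X,\partial X)$ is homeomorphic to $(\R^n_+,\R^{n-1})$.
\item Every such $x$ is a limit of points of $\partial X_i$. For each $\delta>0$ there is $r>0$ such that, whenever $\partial X_i\ni x_i\to x$, the balls $B_r(x_i)$ are eventually $\delta$-flat.
\item If every $X_i$ has empty boundary, so does $X$.
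\end{enumerate}
\end{Thm}

In particular, for each $\delta$ the centers of $\delta$-flat balls form a dense open subset of $\partial X$ with $\HH^{n-1}$-null complement.

\subsection{The two doubles}
For a small dimensional constant $\veps(n)$, the set $A(X)=\{\theta>1-\veps(n)\}$ is an open topological manifold \cite{KM21}. Suppose $\partial X=\emptyset$. Then $X\setminus A(X)$ has dimension at most $n-2$, and $X$ is \emph{orientable} when $A(X)$ is. We recall two facts from \cite[Lemma 2.2 and Section 4]{BBP24}.
\begin{enumerate}
\item[(A1)] If $E$ is closed and $\HH^{n-1}(E)=0$, each point outside $E$ is joined to almost every point by a geodesic avoiding $E$.
\item[(A2)] If $X_i\to X$ without boundary and without collapse, then for each compact subset of $A(X)$ and large $i$, a loop in that set reverses orientation if and only if the uniformly close loops in $X_i$ do. Limits of orientable spaces are orientable.
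\end{enumerate}

We treat two cases together.
\begin{enumerate}
\item[(D)] $\partial X\neq\emptyset$, $Y=DX$, and $\FF=\partial X$.
\item[(O)] $X$ is non-orientable without boundary, and $Y$ is the completion of the orientation cover of $A(X)$ with its length distance. Here $\FF$ is the set of points with no orientable neighborhood.
\end{enumerate}
In both cases $Y$ is a proper geodesic space with an isometric involution $\Gamma$ and a quotient map $\pi:Y\to X=Y/\Gamma$. The fixed set is $\pi^{-1}(\FF)$, and $\pi$ is a locally isometric double cover over $X\setminus\FF$. For (O), see \cite[Theorem 3.1 and Lemma 3.3]{BBP24}. The set $\FF$ is closed, null, and disjoint from $A(X)$.

By locality, $Y$ is infinitesimally Hilbertian, so Lipschitz functions are dense in $W^{1,2}(Y)$. The $\Gamma$-even part of this space is $W^{1,2}(X)$. Odd Lipschitz functions vanish over $\FF$, so the odd part is the closure of those vanishing near $\pi^{-1}(\FF)$. In case (D) we restrict odd functions to one sheet and identify the odd part with $W^{1,2}_0(X\setminus\partial X)$. For odd $u$, both $|u|$ and $|\nabla u|$ are functions on $X$, and $\Delta|u|\ge-|\Delta u|$. In particular $u$ is locally bounded if $\Delta u$ is.

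The space $Y$ has the Sobolev-to-Lipschitz property. In case (O) this follows from the definition of the distance. In case (D), a function with gradient at most $1$ is $1$-Lipschitz on each sheet. Its odd part vanishes quasi-everywhere on $\partial X$, hence everywhere on $\partial X$, since flat boundary balls have positive capacity. So the two pieces agree along $\partial X$.

\subsection{Bochner sets}
An \emph{odd solution over} an open set $V\subset X$ is an odd $u\in W^{1,2}_\loc(\pi^{-1}V)$ such that $g=\Delta u$ is locally Lipschitz. We always write $f=|\nabla u|^2$.

\begin{Def}
An open set $\Omega\subset X$ is a \emph{Bochner set} if every odd solution over every open $V\subset\Omega$ satisfies
\begin{equation}\label{E:B}
f\in W^{1,2}_\loc(V)\cap L^\infty_\loc(V),\qquad \tfrac12\Delta f\ge\nabla u\cdot\nabla g+Kf\quad\text{in }V.
\end{equation}
\end{Def}

This is a local property, and $X\setminus\FF$ has it. Under \eqref{E:B}, $\Delta f$ is a measure. Since \eqref{E:bochner} holds outside the null set $\FF$, it then holds in all of $V$. If $g=0$, the inequality $|\nabla f|^2\le4f|\nabla^2u|^2$ gives $\Delta|\nabla u|\ge K|\nabla u|$.

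\begin{Lem}\label{L:oddgradient}
If $B_r(x)$ is a Bochner set, $Kr^2\ge-1$ and $r\le\operatorname{diam}(X)/10$, then \eqref{E:gradient} holds for odd functions over $B_r(x)$ with bounded Laplacian.
\end{Lem}
\begin{proof}
For harmonic functions, use \eqref{E:mean} and the Caccioppoli inequality. In general, fix $z\in B_{r/2}(x)$, put $r_j=2^{-j-2}r$, and let $u_j$ be the odd harmonic replacement of $u$ over $B_{r_j}(z)$. With $b=\sup|\Delta u|$, the maximum and energy estimates give
\[
|u-u_j|\le Cr_j^2b,\qquad \fint_{B_{r_j}(z)}|\nabla(u-u_j)|^2\le Cr_j^2b^2.
\]
The harmonic case yields $|\nabla(u_{j+1}-u_j)|\le Cr_jb$ on $B_{r_{j+2}}(z)$. Summing in $j$ bounds the averages of $f$ on all the balls $B_{r_j}(z)$, and the Lebesgue differentiation theorem concludes.
\end{proof}

\section{Main lemma}\label{S:main}

This section deals with case (D). An odd solution satisfies $|g|\le\Lip(g)\rho$ near $\partial X$.

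\begin{Lem}\label{L:main} (Main lemma).
There is $\delta_0=\delta_0(n)>0$ with the following property. Let $B_r(p)$ be $\delta_0$-flat and let $u$ be an odd solution over it. Suppose that, for some $c\ne0$,
\begin{equation}\label{E:nondeg}
|u-c\rho|\le\delta_0|c|r,\qquad r|g|\le\delta_0|c|\qquad\text{on }B_r(p).
\end{equation}
Then \eqref{E:B} holds in $B_{\delta_0r}(p)$.
\end{Lem}

Ahlfors regularity and the Poincar\'e inequality give a uniform capacity density for the boundary in a flat ball. Odd solutions therefore satisfy uniform H\"older estimates up to the boundary \cite{BMS01}, and we obtain the following \emph{compactness principle}. On $\delta_i$-flat unit balls with $\delta_i\to0$, uniformly bounded odd solutions with $\sup|g_i|\to0$ subconverge locally uniformly to a harmonic function on the half-ball that vanishes on the flat face. The convergence is strong in $W^{1,2}_\loc$ away from the boundary. Also, $\rho\to y_n$ strongly in $W^{1,2}$, because $|\nabla\rho|=1$. Hence the odd harmonic replacements of $\rho$ converge to $y_n$.

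To prove Lemma~\ref{L:main}, normalize $r=c=1$. We choose small constants $\eta\gg\veps\gg\delta_0$ in this order, depending only on $n$. The letter $C$ denotes dimensional constants, and $C_\eta$ may also depend on $\eta$. The letter $C'$ may depend on all the data, but not on the parameters $s,\beta,\Lambda$ introduced below.

\subsection{Normalized coordinates}
Choose a harmonic map $v:B_{1/2}(p)\to\R^{n-1}$ approximating $y'$, with error tending to zero with $\delta_0$. Set
\[
G_{ij}=\nabla v_i\cdot\nabla v_j,\qquad T_i=\nabla v_i\cdot\nabla u.
\]
Repeated indices $i,j$ are summed from $1$ to $n-1$.

\begin{Lem}\label{L:transform}
For $x\in\partial X\cap B_{1/4}(p)$ and $r\le10^{-3}$, there are $a(x,r)>0$, $A(x,r)\in GL(n-1)$ and a chart $y$ of $B_{100r}(x)$ such that the map $F=(A(v-v(x)),u/a)$ satisfies:
\begin{enumerate}
\item $|F-y|\le\veps r$ on $B_{100r}(x)$;
\item the Gram matrix of $\nabla F$ is $\veps$-close to $I$ in mean on $B_{50r}(x)\cap\{\rho>r/10\}$.
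\end{enumerate}
If $\dd(x,x')\le50r$ and $r'/r\in[1/100,100]$, then $a'/a$ and the singular values of $A'A^{-1}$ lie in $[1-\veps,1+\veps]$.
\end{Lem}
\begin{proof}
Fix $\veps'\ll\veps$. At the initial scale, $|F-y|\le\veps'r$ with $a=1$ and $A$ orthogonal. Suppose this estimate holds at scale $r$, and rescale to $r=1$. The Laplacian of the last component of $F$ is at most $C\delta_0$, since inductively $a\ge r^{C\veps'}$ before rescaling.

As $\delta_0\to0$, the map $F$ subconverges to a harmonic map that is $\veps'$-close to the identity. Its first $n-1$ components extend evenly and its last component extends oddly. The limit therefore equals $Ly+O(\veps'|y|^2)$, where $L$ is block diagonal and $|L-I|\le C\veps'$. For a small dimensional $t$, replacing $F$ by $L^{-1}F$ gives the estimate at scale $t$, up to an orthogonal change of $y'$. Iteration proves (1) at all scales. Compactness gives (2), and comparing charts on overlapping balls gives the last assertion.
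\end{proof}

For an interior point $z$ near $p$, choose measurably a nearest boundary point $x$ and put $a(z)=a(x,\rho(z))$ and $A(z)=A(x,\rho(z))$. Then $u=(1+O(\veps))a\rho>0$. The interior estimates give
\begin{equation}\label{E:rough}
|\nabla u|\le Ca,\qquad |A\nabla v|\le C,\qquad \fint_{B_{\rho(z)/2}(z)}|\nabla^2u|^2\le C\frac{a(z)^2}{\rho(z)^2}.
\end{equation}
For $z\in B_{20r}(x)$, the ratio $a(z)/a(x,r)$ and the singular values of $A(z)A(x,r)^{-1}$ lie between $C^{-1}(\rho(z)/r)^\veps$ and $C(\rho(z)/r)^{-\veps}$. In particular $|\nabla u|\le C\rho^{-\veps}$.

We also use the weighted Poincar\'e inequality of Boas--Straube type \cite{BS88}. With $W=B_{10r}(x)\cap\{\rho>r/2\}$, every $\varphi\in W^{1,1}_\loc(X\setminus\partial X)$ satisfies
\begin{equation}\label{E:chain}
\int_{B_{10r}(x)}|\varphi-\varphi_W|\le C\int_{B_{20r}(x)}\rho\,|\nabla\varphi|,
\end{equation}
where $\varphi_W$ is the mean over $W$. To see this, use flatness to join each Whitney ball to $W$ by a chain with boundedly many balls of each dyadic size. The balls whose chains pass through a given ball lie in a fixed dilate of it. Summing the Poincar\'e inequalities along the chains gives \eqref{E:chain}.

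\subsection{Cells}
Fix a Lipschitz function $\chi$ compactly supported in $B_{\delta_0}(p)$, and put $w=\chi^2$. Let $s<s_0$, where $s_0$ is small. For $x\in\partial X$ near the support of $\chi$, let $r=\dd(x,\{u\ge s\})$. Then $a(x,r)r=(1+O(\veps))s$, and $r$ changes by a factor $1+O(\veps)$ as the center moves in $B_{50r}(x)$.

Choose a maximal disjoint family of the balls $B_{r/10}(x)$. The \emph{cells} $Q=B_{3r}(x)$ cover $\{u\le2s\}\cap\operatorname{supp}\chi$. The balls $Q^*=B_{20r}(x)$ have bounded overlap and lie in $\{u<40s\}$. Ahlfors regularity gives $\sum r^{n-1}\le C$, and hence
\begin{equation}\label{E:negligible}
\sum_{\text{cells}}s^2r^{n-4}\cdot r^{3/2}\le C's^{1/4}.
\end{equation}

To \emph{normalize} a cell, divide distances by $r$, replace $u$ by $u/s$, and replace $v$ by $A(x,r)(v-v(x))/r$. Each energy integral below equals $s^2r^{n-4}$ times its normalized version. We keep the letter $r$ for the original radius. After normalization, $(v,u)$ is $C\veps$-close to a chart, $|\nabla v|\le C$ on $Q^*$, and
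\[
|g|\le C'r^{3/2},\qquad|\nabla\chi|\le C'r,\qquad|K|\le C'r^2.
\]
In a normalized cell put
\[
\fu^2=\int_{Q^*}u^{3/2}|\nabla^2u|^2,\qquad \fv^2=\int_{Q^*}u^{1/2}|\nabla^2v|^2,\qquad\chi_*=\sup_{Q^*}|\chi|.
\]
We have $\fu,\fv\le C$ by \eqref{E:rough} and \eqref{E:bochner}. Since $u^{-1/2}$ is integrable, $\int_{Q^*}|\nabla^2v|\le C\fv$.

Return to the original scale, set $h=a|A\nabla^2v|$, and define
\[
U(s)=\int_{\{u<40s\}}w\Big(\frac us\Big)^{3/2}|\nabla^2u|^2,\qquad
V(s)=\int_{\{u<40s\}}w\Big(\frac us\Big)^{1/4}h^2.
\]
The comparison of normalizations, the inequality $\chi_*^2\le2w+C'r^2$ on $Q^*$, and \eqref{E:negligible} give
\begin{equation}\label{E:sum}
\begin{split}
\sum s^2r^{n-4}\chi_*^2\fu^2&\le CU(s)+C's^{1/4},\\
\sum s^2r^{n-4}\chi_*^2\fv^2&\le CV(s)+C's^{1/4}.
\end{split}
\end{equation}

The boundary conditions enter through the next estimate.

\begin{Lem}\label{L:tilt}
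In a normalized cell,
\[
\|T\|_{L^2(W)}\le C(\fu+\fv)+C'r^{3/2},\qquad \|T\|_{L^4(W)}^2\le\eta(\fu+\fv)+C'r^{3/2}.
\]
\end{Lem}
\begin{proof}
Let $\GG$ be the Gram matrix of $\nabla F$, where $F=(v,u)$, and let $\bar\GG=I+O(\veps)$ be its mean on $W$. We have $|\nabla\GG|\le C\rho^{-\veps}(|\nabla^2u|+|\nabla^2v|)$. By \eqref{E:chain} and the Cauchy--Schwarz inequality,
\[
e:=\int_Q|\GG-\bar\GG|+\sup_Q|g|\le C(\fu+\fv)+C'r^{3/2}.
\]
For $\phi\in C_c^\infty(B_2(0))$, with $B_2(0)\subset\R^n$, write $\lambda(\phi)=\int_Q\phi(F)$. Testing $\Delta v_i=0$ with $\phi(F)$ gives
\begin{equation}\label{E:weak}
\sum_{b=1}^n\bar\GG_{ib}\,\lambda(\partial_b\phi)=O(e),\qquad i<n.
\end{equation}
If $\phi$ vanishes on $\{y_n=0\}$, we may also test $\Delta u=g$, which gives \eqref{E:weak} for $i=n$. For such $\phi$ it follows that $\lambda(\partial_b\phi)=O(e)$ for every $b$.

Now fix $\phi=\alpha(y')\psi(y_n)$, with $\alpha$ and $\psi$ supported in the unit balls, $\int\alpha=1$ and $\psi(0)=1$. On $[0,\infty)$ write $\psi=\psi_1+\Psi'$, where $\psi_1$ and $\Psi$ vanish at $0$ and on $[1,\infty)$. Then
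\[
\partial_i\phi=\partial_i(\alpha\psi_1)+\partial_n(\Psi\,\partial_i\alpha),
\]
so $\lambda(\partial_i\phi)=O(e)$ for $i<n$. By volume convergence, $\lambda(\partial_n\phi)$ is close to $-1$. Thus \eqref{E:weak} gives $\bar\GG_{in}=O(e)$. The Poincar\'e inequality on a neighborhood of $W$ proves the first estimate.

On that neighborhood $T$ is bounded, $\|\nabla T\|_2\le C(\fu+\fv)$, and $\|T\|_2^2\le C\veps$. The Sobolev and H\"older inequalities give
\[
\int_W|T|^4\le C\int_W|T|^{2+4/(n+1)}\le C\|T\|_{W^{1,2}}^2\,\veps^{2/(n+1)},
\]
which proves the second estimate.
\end{proof}

Summing over the cells, we obtain
\begin{equation}\label{E:tilt}
\int_{\{s<u<2s\}}w\,\frac{|AT|^2}{\rho^2}\le C\big(U(s)+V(s)\big)+C's^{1/4}.
\end{equation}

\subsection{The inequality on one layer}
Fix a smooth function $k$ that is positive on $(1,2)$, vanishes elsewhere, and has integral $1$. Put $k_s(t)=s^{-1}k(t/s)$ and $\psi_s(t)=\int_t^\infty k_s$. For $z\in\{u\le2s\}$ near the support of $\chi$, let $R(z)=\dd(z,\{u\ge4s\})$ and define
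\[
\EE\varphi(z)=\frac{\int(R(z)-\dd(z,\cdot))_+\,k_s(u)\,\varphi}{\int(R(z)-\dd(z,\cdot))_+\,k_s(u)}.
\]
In a normalized cell, the kernel is bounded, Lipschitz in $z$, and supported in $W$. The denominator is bounded below. Hence $\EE G=I+O(\veps)$ and $\EE f=1+O(\veps)$. On $Q\cap\{u\le2\}$, the Poincar\'e inequality gives
\begin{equation}\label{E:average}
\begin{split}
\|\nabla\EE G\|_\infty+\|G-\EE G\|_{L^2(\{u\ge1\})}&\le C\fv,\\
\|\nabla\EE f\|_\infty+\|f-\EE f\|_{L^2(\{u\ge1\})}&\le C\fu.
\end{split}
\end{equation}
Set $B=(\EE G)^{-1}$, $M=(\EE f)B$ and $\tau_s=B^{ij}T_iT_j$. Define
\begin{align*}
D(s)&=\int(1-\psi_s(u))\Big[\tfrac12\nabla f\cdot\nabla w+w\big(|\nabla^2u|^2+\nabla u\cdot\nabla g+Kf\big)\Big],\\
H(s)&=\int\psi_s(u)\,w\,M^{ij}\langle\nabla^2v_i,\nabla^2v_j\rangle.
\end{align*}
Comparing normalizations and using $\nabla^2v\in L^2$, we get
\begin{equation}\label{E:H}
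C^{-1}\int_{\{u<s\}}w\Big(\frac us\Big)^{5\veps}h^2\le H(s)\le C's^{-5\veps}.
\end{equation}

\begin{Lem}\label{L:layer}
For $s<s_0$,
\[
D(s)+H(s)\le\int k_s'(u)\,wf\tau_s+C\eta\,U(s)+C_\eta V(s)+C's^{1/4}.
\]
\end{Lem}
\begin{proof}
Write $k,k',\psi,\tau$ for $k_s(u),k_s'(u),\psi_s(u),\tau_s$. We use $\approx$ for equality up to an integral whose contribution in each normalized cell is bounded in absolute value by
\begin{equation}\label{E:admissible}
\chi_*^2(C\eta\,\fu^2+C_\eta\fv^2)+C'r^{3/2}.
\end{equation}
Such errors are allowed by \eqref{E:sum} and \eqref{E:negligible}. By \eqref{E:average} and Lemma~\ref{L:tilt}, the bound \eqref{E:admissible} holds for the following normalized integrands:
\begin{gather*}
kw|f-\EE f||\nabla^2v|,\qquad kw|\nabla^2u|\big(|G-\EE G|+|T|^2\big),\qquad k|T||\nabla w|,\\
kw|T|\big(|\nabla^2v|+|\nabla B|\big),\qquad \psi|\nabla(wM)||\nabla^2v|,\qquad kw|g|,\qquad\psi w|K|.
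\end{gather*}
Indeed, the products of $\fu$ with $\fv$ are handled by Young's inequality, and the only multiple of $\fu^2$ has the factor $\eta$. For the terms containing $\nabla w$, use $|\nabla w|\le C'r\chi_*$.

Test the interior Bochner inequality for $u$ with $(1-\psi)w$. This gives
\begin{equation}\label{E:first}
D(s)\le-\Phi,\qquad \Phi:=\int kw\,\nabla^2u(\nabla u,\nabla u).
\end{equation}
Applied to all linear combinations of the $v_i$, inequality \eqref{E:bochner} says that the matrix of measures
\[
\tfrac12\Delta G_{ij}-\langle\nabla^2v_i,\nabla^2v_j\rangle-KG_{ij}
\]
is positive semidefinite, also on $\partial X$. Testing it with the Lipschitz positive semidefinite matrix $\psi wM$, we find
\begin{equation}\label{E:second}
\begin{split}
H(s)&\le-\tfrac12\int\nabla G_{ij}\cdot\nabla(\psi wM^{ij})-K\int\psi wM^{ij}G_{ij}\\
&\approx\Phi':=\int kwfB^{ij}\,\nabla^2v_i(\nabla v_j,\nabla u).
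\end{split}
\end{equation}
It remains to compare $\Phi'$ with $\Phi$. All integrals in this comparison are supported away from $\partial X$.

Put $P=B^{ij}\nabla v_i\otimes\nabla v_j$ and $Z=P\nabla u=B^{ij}T_i\nabla v_j$. Since
\[
\nabla v_j\cdot\nabla T_i=\nabla^2v_i(\nabla v_j,\nabla u)+\nabla^2u(\nabla v_i,\nabla v_j)
\]
and $\Delta v_j=0$, integration by parts gives
\begin{equation}\label{E:parts}
\Phi'\approx-\int k'wf\tau-\int kw\,\nabla f\cdot Z-\int kwf\,\langle\nabla^2u,P\rangle.
\end{equation}
Consider the tensor
\[
S=f(I-P)-\nabla u\otimes\nabla u+\nabla u\otimes Z+Z\otimes\nabla u.
\]
On the layer in a normalized cell, we claim that $|S|\le C(|G-\EE G|+|T|^2)$. Where $|G-\EE G|>1/4$, this holds because $S$ is bounded. Elsewhere, let $\Pi$ be the orthogonal projection onto the hyperplane spanned by the $\nabla v_i$. Then $|P-\Pi|\le C|G-\EE G|$ and $|\Pi\nabla u|\le C|T|$. If $P$ is replaced by $\Pi$, the tensor $S$ becomes exactly
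\[
|\Pi\nabla u|^2(I-\Pi)+\Pi\nabla u\otimes\Pi\nabla u,
\]
because $I-\Pi$ has rank one. This proves the claim.

Using $\tr\nabla^2u=g$, we have
\[
-f\langle\nabla^2u,P\rangle=\nabla^2u(\nabla u,\nabla u)-\nabla f\cdot Z-fg+\langle\nabla^2u,S\rangle.
\]
Thus \eqref{E:parts} becomes
\[
\Phi'\approx\Phi-\int k'wf\tau-2\int kw\,\nabla f\cdot Z.
\]
Finally, $\nabla u\cdot\nabla\tau=\nabla f\cdot Z+O\big(|T|(|\nabla^2v|+|\nabla B|)\big)$ in a normalized cell. One more integration by parts gives
\[
\int kw\,\nabla f\cdot Z\approx\int kw\,\nabla u\cdot\nabla\tau\approx-\int k'wf\tau.
\]
Hence $\Phi'\approx\Phi+\int k'wf\tau$. Adding \eqref{E:first} and \eqref{E:second} proves the lemma.
\end{proof}

\subsection{Averaging over the layers}
\begin{proof}[Proof of Lemma~\ref{L:main}]
For $0<\beta<1$ and $\Lambda\ge1$, put
\[
\omega(s)=\min\{s^\beta,\Lambda s^{1+\eta}\},\qquad d\mu=\omega(s)\,\frac{ds}s\quad\text{on }(0,s_0).
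\]
The function $\omega$ is increasing and $\omega(s)/s^{1+\eta}$ is nonincreasing. By \eqref{E:rough} and $\veps\ll\eta$, the quantity $J=\int w\,\omega(u)|\nabla^2u|^2$ is finite. So is $\int H\,d\mu$, by \eqref{E:H}. We integrate Lemma~\ref{L:layer} against $\mu$ and estimate its terms.

First, Fubini's theorem gives $\int U\,d\mu\le CJ$.

Second, fix a large $N$ and take $\veps$ so small that $N^{10\veps}\le2$. For $t\le s_0/N^2$, monotonicity of $\omega$ gives
\begin{align*}
\int_{t/40}^{s_0}\Big(\frac ts\Big)^{1/4}d\mu(s)
&\le C\omega(Nt)+N^{-1/8}\int_{Nt}^{s_0}\Big(\frac ts\Big)^{5\veps}d\mu(s)\\
&\le\frac C{\log N}\int_t^{s_0}\Big(\frac ts\Big)^{5\veps}d\mu(s).
\end{align*}
The region $\{u>s_0/N^2\}$ contributes at most $C'$. By \eqref{E:H},
\begin{equation}\label{E:absorb}
\int V\,d\mu\le\frac C{\log N}\int H\,d\mu+C'.
\end{equation}

Third, for $t<s_0$ we have
\[
\int k_s(t)\,d\mu(s)=\int_1^2k(\sigma)\,\frac{\omega(t/\sigma)}{t/\sigma}\,\frac{d\sigma}\sigma.
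\]
The logarithmic derivative of $\omega(t)/t$ is at most $\eta/t$. Differentiating, we get
\[
\int k_s'(t)\,d\mu(s)\le C\eta\,\frac{\omega(t)}{t^2},\qquad\text{while}\qquad\int|k_s'(t)|\,d\mu(s)\le C\frac{\omega(t)}{t^2}.
\]
On $\{s<u<2s\}$ we have $\tau_s=(1+O(\veps))|AT|^2$, where $|AT|$ does not depend on $s$. Also $f/u^2\le C/\rho^2$. Therefore \eqref{E:tilt} gives
\begin{align*}
\iint k_s'(u)\,wf\tau_s\,d\mu(s)
&\le C\eta\int_{\{u<s_0\}} w\,\omega(u)\frac{|AT|^2}{\rho^2}+C'\\
&\le C\eta\int(U+V)\,d\mu+C'.
\end{align*}
All these integrals converge absolutely.

Choose $N$, depending on $n$ and $\eta$, so that \eqref{E:absorb} absorbs every $V$ term into $\int H\,d\mu$. We obtain
\begin{equation}\label{E:final}
\int D\,d\mu\le C\eta J+C'.
\end{equation}

Let $I(s)=\int_{\{u>2s\}}w|\nabla^2u|^2$. Since $\frac12|\nabla f\cdot\nabla w|\le\frac12w|\nabla^2u|^2+2f|\nabla\chi|^2$, we have $D(s)\ge\frac12I(s)-C'$. Fubini's theorem gives $J\le C\int I\,d\mu+C'$. For small $\eta=\eta(n)$, inequality \eqref{E:final} therefore implies $\int I\,d\mu\le C'/\beta$. Let $\Lambda\to\infty$, multiply by $\beta$, and let $\beta\to0$. This proves $\int w|\nabla^2u|^2<\infty$.

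Now $J\le C'$ uniformly in $\beta$ and $\Lambda$, and $D(s)$ has a finite limit as $s\to0$. The same passage to the limit in \eqref{E:final} gives $D(0+)\le0$, that is,
\begin{equation}\label{E:limit}
\int\tfrac12\nabla f\cdot\nabla w+w\big(|\nabla^2u|^2+\nabla u\cdot\nabla g+Kf\big)\le0.
\end{equation}
This extends to every nonnegative compactly supported Lipschitz $w$: take $\chi=\zeta\sqrt{w+\sigma}$, with a cutoff $\zeta$, and let $\sigma\to0$.

By \eqref{E:chain} and the interior Poincar\'e inequality, $|\nabla u|$ satisfies a Poincar\'e inequality on all small balls, with right-hand side $|\nabla^2u|\in L^2_\loc$. Hence $|\nabla u|\in W^{1,2}_\loc$ across the boundary \cite{HK00}. We may thus integrate by parts in \eqref{E:limit} when $w$ is a test function, and \eqref{E:mean} shows that $f$ is locally bounded. Then $f\in W^{1,2}_\loc$, and \eqref{E:B} follows.
\end{proof}

We can now drop the hypothesis \eqref{E:nondeg}.

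\begin{Pro}\label{P:flat}
There is $\delta_1=\delta_1(n)>0$ such that the center of every $\delta_1$-flat ball has a Bochner neighborhood.
\end{Pro}
\begin{proof}
Work in the concentric half-ball. Let $x$ be a boundary point there, and let $u$ be an odd solution over a neighborhood of $x$. For small $r$ we first claim that
\begin{equation}\label{E:flatgradient}
\sup_{B_{r/C}(x)}|\nabla u|\le Cb,\qquad b=r^{-1}\sup_{B_r(x)}|u|+r^2\Lip(g).
\end{equation}
Let $u_0$ be the odd harmonic replacement of $\rho$ over $B_r(x)$. By the compactness principle, both $u_0$ and $u_0+\delta_0u/(10b)$ satisfy \eqref{E:nondeg} on $B_{r/2}(x)$ with $c=1$. Lemma~\ref{L:main} and \eqref{E:mean} bound both gradients, which proves the claim.

If $u$ satisfies \eqref{E:nondeg} on some small ball centered at $x$, then \eqref{E:B} holds near $x$. Suppose it satisfies \eqref{E:nondeg} on no such ball. Put
\[
N(r)=\max\Big\{\sup_{B_r(x)}|u|,\ \delta_1^{-1}\Lip(g)\,r^{3/2}\Big\}.
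\]
Fix a small $t$ and take $\delta_1$ small in terms of $t$. By compactness and odd reflection, there is $c\in\R$ with $|u-c\rho|\le Ct^2N(r)$ on $B_{tr}(x)$. Since \eqref{E:nondeg} fails on this ball, $|c|tr\le C\delta_0^{-1}t^2N(r)$. For a suitable $t=t(n)$, it follows that $N(tr)\le t^{3/2}N(r)$. Iterating and using \eqref{E:flatgradient}, we find that the essential supremum of $f$ on $B_r(x)$ tends to $0$ with $r$.

Thus $f$ is locally bounded. For each $\sigma>0$, the function $(f-\sigma)_+$ vanishes near every point that has no neighborhood on which \eqref{E:B} holds. By Kato's inequality, it belongs to $W^{1,2}_\loc$ and
\[
\tfrac12\Delta(f-\sigma)_+\ge\mathbf 1_{\{f>\sigma\}}(\nabla u\cdot\nabla g+Kf).
\]
The Caccioppoli inequality bounds these functions uniformly in $W^{1,2}_\loc$. Letting $\sigma\to0$ gives \eqref{E:B}.
\end{proof}

\section{Regularity of the two doubles}\label{S:double}

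\subsection{Blow-ups along a closed set}
Let $Z\subset X\setminus A(X)$ be closed and nonempty. By Baire's theorem, the lower semicontinuous function $\theta|_Z$ has a point of continuity $p$. A \emph{blow-up} is a limit
\[
(X,r_i^{-1}\dd,x_i,Z)\to(X_\infty,\dd,o,Z_\infty),\qquad Z\ni x_i\to p,\quad r_i\to0.
\]
The phrase ``$(x,r)$ near $(p,0)$'' will always include the condition $x\in Z$.

If $Z\ni z_i\to p$ and $s_i\to0$, Bishop--Gromov monotonicity and continuity of $\theta|_Z$ show that the volume ratio of $B_{s_i}(z_i)$ tends to $\theta(p)$. Hence $X_\infty$ is a cone about each point of $Z_\infty$. By the splitting theorem,
\begin{equation}\label{E:cone}
X_\infty=\R^k\times C(\Sigma),\qquad Z_\infty\subset\R^k\times\{\text{tip}\},
\end{equation}
where $k\le n-1$ is maximal and $\Sigma$ is connected. We call $\R^k\times\{\text{tip}\}$ the \emph{spine}.

The set $\mathcal C$ of pointed blow-up cones is compact. It is also connected. Indeed, given sequences $(x_i,r_i)$ and $(x_i',r_i')$, choose $R_i\to0$ much larger than $r_i$, $r_i'$ and $\dd(x_i,x_i')$. Increase the scale continuously from $r_i$ to $R_i$, change the base point to $x_i'$, and decrease the scale to $r_i'$. These pointed spaces stay within $o(1)$ of $\mathcal C$, and the one jump has size $o(1)$.

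The next lemma reduces the study of loops in $X\setminus Z$ to loops that can be seen in a blow-up.

\begin{Lem}\label{L:push}
There is $\Lambda>1$ such that the following holds for $(x_0,R)$ near $(p,0)$. Every loop in $B_R(x_0)\setminus Z$ is homotopic in $B_{\Lambda R}(x_0)\setminus Z$ to a product of conjugates of loops, each contained in a set
\[
B_r(x)\setminus B_{r/\Lambda}(Z),\qquad x\in Z,\quad r\le\Lambda R,\quad B_{2r}(x)\subset B_{\Lambda R}(x_0).
\]
\end{Lem}
\begin{proof}
By \eqref{E:cone}, $B_4(o)\setminus Z_\infty$ is connected in every blow-up. By compactness, for each $\sigma\in(0,1/2]$ there is $c(\sigma)\in(0,1/4]$ such that, for $(x,r)$ near $(p,0)$:
\begin{enumerate}
\item $B_r(x)$ contains a point at distance at least $r/2$ from $Z$;
\item any two points of $B_{3r}(x)\setminus B_{\sigma r}(Z)$ are joined in $B_{4r}(x)\setminus B_{c(\sigma)r}(Z)$.
\end{enumerate}
We use this for the two values $1/2$ and $\sigma=c(1/2)/2$.

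Suppose a loop has distance at least $t$ from $Z$, and put $r=t/\sigma$. Divide the loop into arcs of diameter less than $t$, with vertices $y_j$. If $\dd(y_j,Z)\ge r/2$, let $y_j'=y_j$. Otherwise choose a nearest point $x_j\in Z$, choose $y_j'\in B_r(x_j)$ by (1), and join $y_j$ to $y_j'$ by (2).

Keep each arc whose endpoints have not moved; it has distance at least $2t$ from $Z$. For each other arc, join $y_j'$ to $y_{j+1}'$ by (2), at distance at least $c(1/2)r=2t$ from $Z$. The old and new loops differ by quadrilaterals. Each lies in a ball of radius $6r$ centered on $Z$, at distance at least $\min\{\sigma,c(\sigma)\}r$ from $Z$.

Repeat with $t$ doubled until $t\ge R$. The displacements form a geometric series, whose sum is at most a fixed multiple of $R$. The final loop is itself of the required kind.
\end{proof}

\subsection{Removing the remaining set}
We return to cases (D) and (O).

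\begin{Thm}\label{T:bochner}
The whole space $X$ is a Bochner set.
\end{Thm}

Suppose not. Let $Z\subset\FF$ be the complement of the largest Bochner set, and choose $p$ as above. No blow-up is a half-space, by Theorem~\ref{T:BNS} and, in case (D), Proposition~\ref{P:flat}. Hence $k\le n-2$ in \eqref{E:cone}, and the spine has zero capacity.

Call a blow-up \emph{plain} if it has no boundary, in case (D), or if it is orientable, in case (O). Say that $\pi$ \emph{splits over} $E\subset X$ if there is a continuous, nowhere vanishing odd function on $\pi^{-1}(E)$.

\begin{Lem}\label{L:split}
Let $(x_i,r_i)$ define a blow-up $X_\infty$.
\begin{enumerate}
\item If $X_\infty$ is not plain, then for large $i$ the map $\pi$ does not split over $B_{2r_i}(x_i)\setminus B_{r_i/2}(Z)$.
\item If $X_\infty$ is plain and $R,\sigma>0$, then for large $i$ it splits over $B_{Rr_i}(x_i)\setminus B_{\sigma r_i}(Z)$.
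\end{enumerate}
\end{Lem}
\begin{proof}
For (1), use the dilations and translations of the cone. They place a point with half-space tangent, or an orientation-reversing loop in $A(X_\infty)$, at distance $1$ from both $o$ and the spine. Now apply Theorem~\ref{T:BNS}(2) or (A2).

For (2), work in the rescaled spaces. The set $\Omega=A(X_\infty)$ is connected and misses the spine. Eventually $\pi$ splits over the regions approximating any given compact connected subset of $\Omega$. In case (D) this follows from lower semicontinuity of the density, and in case (O) from (A2).

Choose a nonzero Lipschitz function $\varphi\ge0$ supported in a small ball of $\Omega$. Transplant it to one sheet and extend it oddly, obtaining $\varphi_i$. Let $u_i=(1-\Delta)^{-1}\varphi_i$. These functions are bounded in $L^\infty$ and in $W^{1,2}$. By Lemma~\ref{L:oddgradient}, their gradients are locally uniformly bounded away from $Z_\infty$. On the chosen sheets they subconverge to a bounded finite-energy solution of $(1-\Delta)u_\infty=\varphi$ in $\Omega$.

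By (A1), $u_\infty$ extends to a locally Lipschitz function on $X_\infty\setminus Z_\infty$. The equation extends as well, because the $\HH^{n-1}$-null set $X_\infty\setminus\Omega$ can be excised by cutoffs with arbitrarily small $L^1$ gradient. Since $Z_\infty$ has zero capacity, $u_\infty=(1-\Delta)^{-1}\varphi$ on $X_\infty$. This function is continuous and strictly positive. Finally, $|u_i|\to u_\infty$ locally uniformly away from $Z_\infty$, so $u_i$ provides the splitting.
\end{proof}

\begin{Lem}\label{L:notplain}
No blow-up is plain.
\end{Lem}
\begin{proof}
The plain cones form a closed subset of $\mathcal C$, by Theorem~\ref{T:BNS}(3) and (A2). The others also form a closed subset. Otherwise a diagonal sequence $(x_i,r_i)$ would converge to a plain cone while satisfying the conclusion of Lemma~\ref{L:split}(1), contrary to Lemma~\ref{L:split}(2). Since $\mathcal C$ is connected, it suffices to exclude that all blow-ups are plain.

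In that event, for each fixed $\Lambda$, the map $\pi$ splits over $B_r(x)\setminus B_{r/\Lambda}(Z)$ for $(x,r)$ near $(p,0)$. If $y\in\FF\setminus Z$ were near $p$, we would contradict this by taking a nearest $x\in Z$ and $r=2\dd(x,y)$. Hence $\FF=Z$ near $p$.

In case (D), this contradicts Proposition~\ref{P:flat} and the density of flat boundary points. In case (O), Lemma~\ref{L:push} shows that the double cover has trivial monodromy over $B_R(p)\setminus Z$ for small $R$. Thus $B_R(p)$ is orientable, contrary to $p\in\FF$.
\end{proof}

\begin{Lem}\label{L:decay}
Consider a blow-up sequence, rescaled to unit size. Let $u_i$ be odd solutions over $B_1(x_i)$ with $|u_i|\le1$ and $\sup|\Delta u_i|\to0$. After passing to a subsequence, there are constants $C$ and $\alpha$ such that
\[
\limsup_{i\to\infty}\ \sup_{z\in Z\cap\bar B_{1/4}(x_i)}\ \sup_{B_t(z)}|u_i|\le Ct^\alpha\qquad(0<t<1/10).
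\]
Here $\alpha=1$ if $k\le n-3$, and $\alpha>1$ if $k=n-2$.
\end{Lem}
\begin{proof}
Harmonic replacement changes $u_i$ by $o(1)$, so we assume $\Delta u_i=0$. Then $|u_i|$ subconverges in $L^2_\loc$ to a subharmonic function $U$. By Lemma~\ref{L:oddgradient}, the convergence is locally uniform away from $Z_\infty$. By \eqref{E:mean}, it suffices to prove that $U\le C\dd(\cdot,z)^\alpha$ on $B_{1/2}(o)$ for $z\in Z_\infty\cap\bar B_{1/4}(o)$.

Suppose $k=n-2$. Then $\Sigma$ is a circle or an interval. A circle would give a plain cone. So we are in case (D), and $X_\infty$ is the product of $\R^{n-2}$ with a planar wedge of angle $\ell<\pi$. By Theorem~\ref{T:BNS}(2), $U$ vanishes on the open faces. Comparison with a harmonic function in the wedge gives the estimate with $\alpha=\pi/\ell$.

Suppose $k\le n-3$. We first show that there is $\lambda<1$ such that odd harmonic functions satisfy
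\[
\sup_{B_{r/2}(x)}|u|\le\lambda\sup_{B_r(x)}|u|\qquad\text{for $(x,r)$ near $(p,0)$}.
\]
Otherwise, normalize a contradicting sequence by $\sup|u|=1$. The weak Harnack inequality for the supersolution $1-|u|$ gives $|u|\to1$ in $L^1_\loc$. By Lemma~\ref{L:oddgradient}, the convergence is locally uniform away from the limit of $Z$. Then $\pi$ splits over $B_{2r/3}(x)\setminus B_{r/6}(Z)$, contrary to Lemmas~\ref{L:notplain} and~\ref{L:split}(1).

Iteration gives $U\le C\dd(\cdot,Z_\infty)^{\gamma}$ on $B_{3/4}(o)$, for some $\gamma\in(0,1)$. Let $h$ be a weak $L^2_\loc$ limit of $|\nabla u_i|$. It is subharmonic away from $Z_\infty$, and $|\nabla U|\le h$. Let $D$ be the distance from the spine. Lemma~\ref{L:oddgradient} gives
\[
h\le C\dd(\cdot,Z_\infty)^{\gamma-1}\le CD^{\gamma-1}\qquad\text{on }B_{2/3}(o).
\]
Away from the spine, $\Delta D^{-1}=(3-n+k)D^{-3}\le0$. For $\sigma>0$, the function $(h-\sigma/D)_+$ vanishes near the spine and is therefore subharmonic in $B_{2/3}(o)$. Apply the mean value inequality and let $\sigma\to0$. We find that $h$ is locally bounded there. So $U$ is locally Lipschitz and vanishes on $Z_\infty$, as required.
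\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bochner}]
We claim that there is $\delta>0$ with the following property. Let $x\in Z\cap B_\delta(p)$ and $r<\delta$. Let $u$ be an odd solution over $B_r(x)$, and let $N>0$ satisfy
\begin{equation}\label{E:amplitude}
|u|\le N,\qquad r^2|\Delta u|\le\delta N\qquad\text{on }B_r(x).
\end{equation}
Then, for some $t<1/10$, the set $Z\cap\bar B_{r/4}(x)$ is covered by finitely many balls $B_{tr/4}(z_j)$ centered on it, with
\begin{equation}\label{E:cost}
\sum_j(tr)^{n-4}N_j^2\le\tfrac12r^{n-4}N^2,\qquad N_j=\max\Big\{\sup_{B_{tr}(z_j)}|u|,\ t^{3/2}N\Big\}.
\end{equation}
If the claim fails, take counterexamples with $\delta\to0$ and pass to a blow-up. For fixed $t$, eventually $Ct^{-k}$ balls suffice, by \eqref{E:cone}. Lemma~\ref{L:decay} bounds the left side of \eqref{E:cost} by
\[
Ct^{\,n-4-k+2\min\{\alpha,3/2\}}\,r^{n-4}N^2.
\]
The exponent is positive in both cases of that lemma. A small $t$ gives a contradiction.

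Now let $u$ be any odd solution over a neighborhood of a point $x\in Z\cap B_{\delta/2}(p)$. Choose $r$ small and $N$ large so that \eqref{E:amplitude} holds. This condition passes to the balls $B_{tr}(z_j)$ with the constants $N_j$. After $m$ iterations, we have covered $Z\cap\bar B_{r/4}(x)$ by balls $B_{r_j/4}(z_j)$ with
\[
r_j\le10^{-m}r,\qquad\sum_j r_j^{n-4}N_j^2\le2^{-m}r^{n-4}N^2.
\]
Let $\xi_m$ be the minimum of Lipschitz cutoffs that vanish on $B_{r_j/4}(z_j)$ and equal $1$ outside $B_{r_j/2}(z_j)$. Then $\xi_m\to1$ away from $Z$. The Caccioppoli inequality gives
\[
\int f|\nabla\xi_m|^2\le C\sum_jr_j^{-2}\int_{B_{r_j/2}(z_j)}f\le C\sum_jr_j^{n-4}N_j^2\longrightarrow0.
\]

Let $\zeta$ be a cutoff supported in $B_{r/4}(x)$. Testing \eqref{E:bochner}, which holds outside $Z$, with $\xi_m^2\zeta^2$ bounds $\int\xi_m^2\zeta^2|\nabla^2u|^2$ uniformly. Hence $\xi_m\zeta|\nabla u|$ is bounded in $W^{1,2}$, and $|\nabla u|\in W^{1,2}_\loc(B_{r/4}(x))$. Next test with $\xi_m\varphi$, where $\varphi\ge0$ is Lipschitz and compactly supported in this ball. The error $\int\varphi|\nabla f||\nabla\xi_m|$ tends to zero by the Cauchy--Schwarz inequality. So the inequality in \eqref{E:B} holds across $Z$. By \eqref{E:mean}, $f$ is locally bounded, and thus $f\in W^{1,2}_\loc$.

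We have shown that $B_{\delta/2}(p)$ is a Bochner set. This contradicts $p\in Z$.
\end{proof}

\subsection{The curvature-dimension condition}
\begin{proof}[Proof of Theorems~\ref{T:double} and~\ref{T:cover}]
The space $Y$ is infinitesimally Hilbertian, has the Sobolev-to-Lipschitz property, and has at most exponential volume growth. By \cite{AGS15,EKS15,CM21,L24}, it is $\RCD(K,n)$ once we prove
\begin{equation}\label{E:BE}
\tfrac12\int f\Delta\varphi\ge\int\varphi\, b,\qquad b=\frac{(\Delta u)^2}n+\nabla u\cdot\nabla\Delta u+Kf.
\end{equation}
Here $f=|\nabla u|^2$, the function $u$ ranges over $D(\Delta)$ with $\Delta u\in W^{1,2}$, and $0\le\varphi\in D(\Delta)$ is bounded with bounded Laplacian.

Subscripts $\pm$ denote even and odd parts. By \eqref{E:gradient}, Lemma~\ref{L:oddgradient} and Theorem~\ref{T:bochner}, $\varphi$ is Lipschitz. Multiplying it by cutoffs lifted from $X$, we may assume it has compact support. By approximation we may replace $u$ by its heat evolution at a positive time. The heat flow of $Y$ preserves positivity and agrees with that of $X$ on even functions. Thus all the functions $\Delta^ju$ are locally bounded, and consequently locally Lipschitz.

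We have $f_+=|\nabla u_+|^2+|\nabla u_-|^2$ and $f_-=2\nabla u_+\cdot\nabla u_-$. By \eqref{E:bochner} and Theorem~\ref{T:bochner},
\[
\mu=\tfrac12\Delta f_+-b_+
\]
is a nonnegative Radon measure on $Y$. Away from $\pi^{-1}(\FF)$, the distribution $\nu=\frac12\Delta f_--b_-$ is odd and satisfies $\mu+\nu\ge0$. Hence $|\nu|\le\mu$ there. Since $|\varphi_-|\le\varphi_+$, inequality \eqref{E:BE} follows from the identity
\begin{equation}\label{E:odd}
\tfrac12\int f_-\Delta\varphi_--\int b_-\varphi_-=\int_{Y\setminus\pi^{-1}(\FF)}\varphi_-\,d\nu.
\end{equation}
If we insert a cutoff $\xi$ vanishing near $\pi^{-1}(\FF)$, this identity holds with an error bounded by
\[
\int\big(|\varphi_-||\nabla f_-|+|f_-||\nabla\varphi_-|\big)|\nabla\xi|.
\]
Locally, $f_-$ is bounded, $\nabla f_-\in L^2$, and $|\varphi_-|\le C\dd(\pi(\cdot),\FF)$.

A compact $\HH^{n-1}$-null subset of $\FF$ can be covered by small balls centered on it with $\sum r_j^{n-1}$ arbitrarily small. The associated cutoff has arbitrarily small error. This proves \eqref{E:odd} in case (O). In case (D), it reduces the proof to a compact set covered by flat balls.

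There we use $\xi=\min\{1,(\rho/\sigma-1)_+\}$, and it remains to show that $\sigma^{-1}\int_{\{\rho<2\sigma\}}|f_-|\to0$ locally. At $\HH^{n-1}$-almost every $x\in\partial X$ the tangent cone is $\R^n_+$. The blow-ups of $u_+-u_+(x)$ and $u_-$ at $x$ are Lipschitz harmonic functions satisfying the Neumann and Dirichlet conditions, respectively. They are therefore linear, with orthogonal gradients. Strong convergence in the interior and boundedness of $f_-$ give $\fint_{B_\sigma(x)}|f_-|\to0$. Ahlfors regularity, Fubini's theorem and dominated convergence now give the required limit. Thus $Y$ is $\RCD(K,n)$.

The measure of $Y$ is $\HH^n$. Away from $\pi^{-1}(\FF)$ there is no boundary. In case (O) the fixed set is $\HH^{n-1}$-null, and in case (D) almost every fixed point has tangent cone $\R^n$. So $\mathcal S^{n-1}\setminus\mathcal S^{n-2}$ is $\HH^{n-1}$-null in $Y$, and hence empty by Theorem~\ref{T:BNS}. In case (O), $Y$ is orientable by construction.
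\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:boundary}]
Pass to a subsequence such that $\partial X_i$ converges to a closed set $E$. By Theorem~\ref{T:BNS}, $\partial X\subset E$. If $E\ne\emptyset$, the doubles converge to two copies of $X$ glued along $E$. By Theorems~\ref{T:double} and~\ref{T:BNS}(3), this limit is an $\RCD(K,n)$ space without boundary.

Suppose $x\in E\setminus\partial X$. Since $\theta\le1/2$ on $E$, the part of $E$ near $x$ lies in $\mathcal S^{n-2}$ and is $\HH^{n-1}$-null. Yet every geodesic joining nearby points in opposite copies meets this part. This contradicts (A1). Hence $E=\partial X$.
\end{proof}

\section{Orbifold structure}\label{S:orbifold}

Let $n=3$. We use the following results of \cite{DP25} for spaces without boundary.
\begin{enumerate}
\item[(T1)] Theorem~\ref{T:orbifold} holds. For $K>0$, the space is a spherical manifold or is homeomorphic to the suspension of $\RP^2$.
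\item[(T2)] Every small ball $B_r(x)$ contracts in $B_{Cr}(x)$, with constants depending only on the curvature bound and a local lower volume bound.
\item[(T3)] For a non-collapsed convergent sequence of compact spaces with bounded diameters, the Gromov--Hausdorff approximations are eventually within $o(1)$ of homeomorphisms.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{T:orbifold}]
We may assume $\partial X\ne\emptyset$. By Theorem~\ref{T:double}, (T1) and (T2) apply to $DX$. This gives the description of $X\setminus\partial X$. Composing contractions with the $1$-Lipschitz retraction $\pi:DX\to X$ gives (T2) for $X$.

Consider a blow-up of $X$, based at boundary points, that is a cone. By Corollary~\ref{C:boundary}, it has boundary. Its cross-section is an Alexandrov surface of curvature at least $1$ with boundary \cite{LS23}, hence a disk. The double of this disk is a sphere. In particular $\mathcal P\cap\partial X=\emptyset$, and $DX$ is a topological manifold near $\partial X$ by (T1).

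By Smith theory, each component of the fixed set of an involution of a $3$-manifold is a mod $2$ cohomology manifold \cite{Bo60}. Such spaces of dimension at most two are topological manifolds \cite[Theorem V.16.32]{Br97}. Since flat boundary points are dense, $\partial X$ is a surface without boundary, embedded as a closed subset of $DX$.

Let $Z\subset\partial X$ be the closed set where this surface is not locally flat. Near each point of $\partial X\setminus Z$, the two local sides lie in different sheets, so $X$ is a manifold with boundary $\partial X$ there. We must show that $Z=\emptyset$. Suppose otherwise, choose a continuity point $p$ of $\theta|_Z$, and take $\Lambda$ from Lemma~\ref{L:push}.

We claim that, for $(x,r)$ near $(p,0)$, every loop in $B_r(x)\setminus B_{r/\Lambda}(Z)$ contracts in $B_{2r}(x)\setminus Z$. If not, blow up a sequence of counterexamples. The limit is a cone over a disk, and $Z_\infty$ lies in its boundary. Thus $B_{3/2}(o)\setminus Z_\infty$ is homeomorphic to a half-ball with a closed subset of its flat face removed. This set is contractible. So the compact set $\bar B_{5/4}(o)\setminus B_{1/(2\Lambda)}(Z_\infty)$ contracts within a fixed compact subset $E$ of it.

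Approximate the $i$-th loop by a broken geodesic in the limit, span it by a disk in $E$, and triangulate the disk finely. Transfer the vertices to the rescaled space and join them by geodesics. By (T2), the resulting triangles, and the small polygons between the two loops, can be filled by disks of diameter $o(1)$. These disks avoid $Z$, because $E$ has positive distance from $Z_\infty$. This proves the claim.

By Lemma~\ref{L:push}, for $(x,R)$ near $(p,0)$, every loop in $B_R(x)\setminus\partial X$ contracts in $B_{\Lambda R}(x)\setminus Z$. The latter set is a manifold with boundary. Using a collar, we can push the contraction off $\partial X$. Hence $DX\setminus\partial X$ is locally simply connected at every point of $Z$ near $p$. It is also locally simply connected at the points of $\partial X\setminus Z$.

Bing's theorem \cite{Bi61} states that a surface in a $3$-manifold is locally flat if its complement is locally simply connected at each of its points. Applied in a neighborhood of $p$, it contradicts $p\in Z$.
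\end{proof}

We shall use the three-dimensional product theorem. If $V$ is a compact $3$-manifold and $S$ is a component of $\partial V$ whose inclusion is a homotopy equivalence, then $(V,S)\cong(S\times[0,1],S\times\{1\})$. This follows from \cite[Theorem 10.2]{He76}, from \cite{Li63} when $S=\RP^2$, and from the Poincar\'e conjecture.

\begin{proof}[Proof of Corollary~\ref{C:positive}]
Apply (T1) to $DX$. Suppose first that $DX$ is a spherical manifold. Its fundamental group is finite, so $\partial X$ is connected and the retract $X$ has finite fundamental group. Since $X$ is orientable, $\partial X$ is a sphere. Then $\pi_1(DX)=\pi_1(X)*\pi_1(X)$, so $X$ is simply connected. It is therefore a ball.

Otherwise $DX$ is the suspension of $\RP^2$, and $X$ has exactly one singular point. Remove a small open conical neighborhood of it and its mirror image. What remains of $DX$ is $\RP^2\times[0,1]$ by \cite[Theorem 2]{Li63}. What remains of $X$ is a retract of this product containing one boundary component. That component includes as a homotopy equivalence, and the product theorem shows that $X$ is the compact cone over $\RP^2$.
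\end{proof}

\section{Topological stability}\label{S:stability}

\begin{proof}[Proof of Theorem~\ref{T:stability}]
By compactness, it suffices to consider a convergent sequence $X_i\to X$ satisfying the bounds and to show that $X_i\cong X$ for large $i$. If $\partial X=\emptyset$, then eventually $\partial X_i=\emptyset$ by Corollary~\ref{C:boundary}, and (T3) applies.

Otherwise $DX_i\to DX$, with approximations that respect the sheets. By (T3), they are within $o(1)$ of homeomorphisms $h_i:DX_i\to DX$. Put $X_i'=h_i(X_i)$. If $\pi_i:DX_i\to X_i$ is the folding map, then
\[
q_i=h_i\circ\pi_i\circ h_i^{-1}
\]
retracts $DX$ onto $X_i'$ and converges uniformly to $\pi$.

By Theorem~\ref{T:orbifold}, $\partial X$ has a collar in $X\setminus\mathcal P$. Reflecting it gives a bicollar $\partial X\times[-2,2]$ in which $\pi(x,t)=(x,|t|)$. For large $i$, the sets $X_i'$ and $X$ agree outside $\partial X\times(-1/2,1/2)$.

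Fix a component $S$ of $\partial X$ and let $V=X_i'\cap(S\times[-1,1])$. By Theorem~\ref{T:orbifold}, $V$ is a compact $3$-manifold with $S\times\{1\}$ as a boundary component. For large $i$, the map $q_i$ sends $S\times[-1,1]$ into $V\cup(S\times[1,2])$. Collapsing the last interval to $\{1\}$ gives a retraction $S\times[-1,1]\to V$.

Hence $V$ is connected, and its inclusion in $S\times[-1,1]$ is injective on all homotopy groups. The composite $S\times\{1\}\subset V\subset S\times[-1,1]$ is a homotopy equivalence, so the first inclusion is one too. By the product theorem, $V\cong S\times[0,1]$ by a homeomorphism fixing $S\times\{1\}$. Doing this for each component of $\partial X$, and extending by the identity, gives $X_i\cong X_i'\cong X$.
\end{proof}

\end{document}
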